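\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Out}{\mathrm{Out}(F)}
\newcommand{\Aut}{\mathrm{Aut}(F)}
\newcommand{\CV}{\overline{\mathrm{CV}}}
\newcommand{\AT}{\mathcal{AT}}
\newcommand{\G}{\mathcal G}
\newcommand{\Gb}{\overline{\mathcal G}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\m}{\mathbf m}
\newcommand{\bx}{\boldsymbol{\xi}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}

\title{The index of a random outer automorphism of a free group}
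\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the attracting tree of a random element of $\mathrm{Out}(F_r)$, $r\geq 3$, has exactly one orbit of branch points, of valence three, so that the generic index is $-1/2$. This holds outside an event of exponentially small probability and needs no moment assumption. The limit tree of the walk almost surely has the same structure.
\end{abstract}

\noindent\textbf{Keywords}: Random walks, Outer automorphisms of free groups, $\R$-trees, Index\\
\noindent\textbf{AMS classification}: 20F65, 20E08, 20E36, 60B15, 20P05.

\tableofcontents

\section{Statement of the results}

Let $F$ be a free group of rank $r\geq 3$. An element $\phi\in\Out$ is \emph{fully irreducible} if no positive power of $\phi$ preserves the conjugacy class of a proper non-trivial free factor. It is \emph{atoroidal} if no positive power preserves the conjugacy class of a non-trivial element. A fully irreducible $\phi$ has an \emph{attracting tree} $T_\phi^+$ and a \emph{repelling tree} $T_\phi^-=T^+_{\phi^{-1}}$. These $\R$-trees are its two fixed points in the compactified Outer space $\CV$.

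A \emph{direction} at a point $b$ of a tree $T$ is a component of $T\setminus\{b\}$. The number of directions is the \emph{valence} of $b$, and $b$ is a \emph{branch point} if its valence is at least three. When $\phi$ is fully irreducible and atoroidal, $F$ acts freely on $T_\phi^+$ with finitely many orbits of branch points. Their valences $m_1\geq\cdots\geq m_s$ form the \emph{valence list} $\m(\phi)$. By Gaboriau--Levitt \cite{GL},
\begin{equation}\label{GLineq}
1\leq \sum_{i=1}^s (m_i-2)\leq 2r-2 .
\end{equation}
The numbers $1-m_i/2$ form the \emph{index list} of $\phi$, and their sum is its (rotationless) \emph{index} \cite{GJLL,HM}. The list plays the role of the stratum of a pseudo-Anosov map, except that the Gauss--Bonnet identity is replaced by the inequality \eqref{GLineq}. Coulbois and Lustig \cite{CL} proved that every list for which the sum in \eqref{GLineq} is at most $2r-3$ is realized by an atoroidal fully irreducible element.\\

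Let $\mu$ be a probability measure on $\Out$, let $X_1,X_2,\ldots$ be independent with law $\mu$, and put $R_n=X_1\cdots X_n$. Write $\Gamma_\mu$ for the semi-group generated by the support of $\mu$. We call $\Gamma_\mu$ \emph{non-elementary} if it contains two fully irreducible elements without a common non-zero power. We call it \emph{large} if it contains an infinite subgroup that is normalized by a finite index subgroup of $\Out$. For instance $\Out$, its finite index subgroups and the kernel of $\Out\to\mathrm{GL}_r(\Z)$ are large.\\

The problem of finding the index and the index list of $R_n$ was raised by Kapovich and Pfaff \cite{KP}. For mapping class groups, Gadre and Maher \cite{GM} answered the parallel question: a random element lies in the principal stratum, so it has as many singularities as possible. The corresponding elements of $\Out$ are the \emph{principal} ones, whose trees have $2r-3$ orbits of trivalent branch points. Algom-Kfir, Kapovich and Pfaff \cite{AKP} studied the axes that pass near a principal axis, and found that orbits of branch points can be lost. Kapovich, Maher, Pfaff and Taylor \cite{KMPT1} then proved, for a class of measures that includes the finitely supported ones with $\Gamma_\mu=\Out$, that with probability tending to one $\m(R_n)=(3,\ldots,3)$, with at least one and at most $2r-3$ entries. To our knowledge this is the best earlier result. It leaves open the number of entries, hence the index, and also whether one value is generic. Our first theorem settles the problem.

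\begin{theo}\label{main}
Let $\mu$ be a probability measure on $\Out$ such that $\Gamma_\mu$ is large. There exist $C,c>0$ such that for every $n\geq1$, with probability at least $1-Ce^{-cn}$, the element $R_n$ is fully irreducible and atoroidal, and
$$\m(R_n)=\m(R_n^{-1})=(3).$$
In particular $R_n$ and $R_n^{-1}$ both have index $-1/2$.
\end{theo}

So, in contrast with a random mapping class, a random outer automorphism has as few singularities as possible.

\begin{remark}
It follows that $R_n$ is principal with exponentially small probability. When $\mu$ is finitely supported and $\Gamma_\mu=\Out$, the ideal Whitehead graph of $R_n$ is a union of triangles with probability tending to one \cite{KMPT1}. By Theorem \ref{main}, there is exactly one triangle.
\end{remark}

\begin{remark}\label{rem-positive}
It is not enough to assume that the support of $\mu$ generates $\Out$ as a group. See Example \ref{positive}.
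\end{remark}

For smaller semi-groups there is still a single generic list. For $k\geq3$, a \emph{$k$-star} of a tree $T$ is an ordered $k$-tuple of distinct directions at one point. Let $\tau_k(T)$ be the number, possibly infinite, of $F$-orbits of $k$-stars. For $\phi$ fully irreducible and atoroidal,
\begin{equation}\label{tau}
\tau_k(T_\phi^+)=\sum_{i=1}^s m_i(m_i-1)\cdots(m_i-k+1).
\end{equation}

\begin{theo}\label{general}
Let $\mu$ be a probability measure on $\Out$ such that:
\begin{itemize}
\item $\Gamma_\mu$ is non-elementary,
\item $\Gamma_\mu$ contains an atoroidal fully irreducible element.
\end{itemize}
Then there exist a list $\m$, depending only on $\Gamma_\mu$, and $C,c>0$ such that for every $n\geq 1$,
$$\p\big(R_n \text{ is fully irreducible and atoroidal, and } \m(R_n)=\m\big)\geq 1-Ce^{-cn}.$$
Among the valence lists of the atoroidal fully irreducible elements of $\Gamma_\mu$, the list $\m$ minimizes all the sums \eqref{tau} simultaneously.
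\end{theo}

The proof has a probabilistic part and a deterministic part. The first rests on the idea by which Aoun \cite{Aoun} compares the spectral radius of a random matrix product with its norm. An element whose attracting region avoids its repelling region is a contraction, and this locates its fixed points. The two regions are governed by independent increments, so a uniform non-concentration bound keeps them apart. We apply this argument repeatedly around the cyclic word $X_1\cdots X_n$. It shows that some conjugate of $R_n$ has both of its trees close to those of any prescribed fully irreducible element of $\Gamma_\mu$. The deterministic part is the following semicontinuity statement.

\begin{theo}\label{semi}
Let $\phi$ be fully irreducible and atoroidal, and let $k\geq3$. There exist neighborhoods $U^\pm$ of $T_\phi^\pm$ in $\CV$ such that every fully irreducible $\psi$ with $T_\psi^+\in U^+$ and $T_\psi^-\in U^-$ satisfies
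$$\tau_k(T_\psi^+)\leq\tau_k(T_\phi^+).$$
\end{theo}

The stability results of \cite{AKP,KMPT1} concern elements $\phi$ of index $\frac32-r$. Theorem \ref{semi} has no such restriction, and we use it at the other end of the range \eqref{GLineq}.\\

The same method describes the limit of the walk. The orbit of a base point of the free factor graph under $(R_n)$ converges almost surely to a boundary point $Z$ \cite{MT}, and such a point is a class of arational trees in $\CV$ \cite{BR,Ham}. In answer to a question of Bestvina, it is shown in \cite{KMPT2}, for a class of finitely supported measures, that the limit tree is trivalent and non-geometric. We determine its number of orbits of branch points.

\begin{theo}\label{trees}
Assume that $\Gamma_\mu$ is large. Almost surely, every tree in the class $Z$ carries a free action and has exactly one orbit of branch points, of valence three.
\end{theo}

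\section{Preliminary reduction}

Here we derive Theorems \ref{main} and \ref{general} from Theorem \ref{semi} and from Theorem \ref{key} below, which locates the fixed points of a conjugate of $R_n$.\\

We begin with notation. From now on a \emph{tree} is an $\R$-tree with a minimal, non-trivial, very small isometric action of $F$. Let $\|g\|_T$ be the translation length of $g\in F$ in $T$. Fix a basis $\A$ of $F$ and let $S$ be its Cayley tree. Let $|T|>0$ be the sum of the $\|g\|_T$ over the words $g$ of length at most two. The space $\CV$ of trees up to scaling is compact and metrizable. We identify it with the set of trees with $|T|=1$, with the topology of pointwise convergence of translation lengths. For $a\in\Aut$, the tree $Ta$ is $T$ with the action precomposed by $a$. This gives a right action of $\Out$, and a left action $\phi\cdot T=T\phi^{-1}$.

Let $\G$ be the free factor graph, $o$ a base point, and $(x|y)_o$ the Gromov product. We use the following known facts.

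\begin{enumerate}
\item[(F1)] \cite{LL,GJLL} Let $\phi$ be fully irreducible. The trees $T_\phi^\pm$ have dense orbits, and they are free if $\phi$ is atoroidal. As metric trees, $T_\phi^+\phi=\lambda_+T_\phi^+$ and $T_\phi^-\phi=\lambda_-^{-1}T_\phi^-$ with $\lambda_\pm>1$. In $\CV$ one has $T\phi^{\pm n}\to T_\phi^\pm$, uniformly on compact subsets of $\CV\setminus\{T_\phi^\mp\}$. Every tree with dense orbits has trivial arc stabilizers.
\item[(F2)] \cite{BFH,KL11} The stabilizer of the point $T_\phi^+\in\CV$ contains $\langle\phi\rangle$ with finite index.
\item[(F3)] \cite{BF} The graph $\G$ is $\delta$-hyperbolic for some $\delta$. An element of $\Out$ is loxodromic on $\G$ if and only if it is fully irreducible.
\item[(F4)] \cite{BR,Ham} The set $\AT\subset\CV$ of arational trees is invariant, consists of trees with dense orbits, and contains all the trees $T_\phi^\pm$. There is a continuous equivariant surjection $\pi:\AT\to\partial\G$. If $g_n\cdot S\to T\in\AT$, then $g_no\to\pi(T)$.
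\end{enumerate}

Put $\Gb=\G\cup\partial\G$. For a loxodromic $\phi$, let $\phi^\pm=\lim\phi^{\pm n}o$. If $W^\pm$ are neighborhoods of $\phi^\pm$ in $\Gb$, then $\phi^n(\Gb\setminus W^-)\subset W^+$ for all large $n$. Because of the passage from the right action to the left action, $\pi(T_\phi^\mp)=\phi^\pm$.

\begin{theo}\label{key}
Assume that $\Gamma_\mu$ is non-elementary. Let $\phi\in\Gamma_\mu$ be fully irreducible and let $V^\pm$ be neighborhoods of $\phi^\pm$ in $\Gb$. There exist $C,c>0$ such that, with probability at least $1-Ce^{-cn}$, the element $R_n$ is conjugate to a fully irreducible $\psi$ with $\psi^+\in V^+$ and $\psi^-\in V^-$.
\end{theo}

We need two geometric lemmas. The first is the classical ping-pong criterion. It takes the place of the proximality criterion used in \cite{Aoun}.

\begin{lemma}\label{closing}
Let $W^+,W^-\subset\Gb$ be small enough neighborhoods of two distinct points of $\partial\G$. If $h\in\Out$ satisfies $h(\Gb\setminus W^-)\subset W^+$, then $h$ is fully irreducible and $h^\pm\in\overline{W^\pm}$.
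\end{lemma}

\begin{proof}
There is a constant $K$ such that small enough neighborhoods are disjoint, miss the closed ball of radius $2K+2\delta$ about $o$, and satisfy $(x|y)_o\leq K$ for $x\in W^+\cap\G$ and $y\in W^-\cap\G$. The hypothesis also gives $h^{-1}(\Gb\setminus W^+)\subset W^-$. Hence $h^{\pm n}o\in W^\pm$ for all $n\geq1$, and
$$d(o,h^2o)=2d(o,ho)-2(ho|h^{-1}o)_o>d(o,ho)+2\delta .$$
This inequality implies that $h$ is loxodromic \cite[Chapter 9]{CDP}. Its fixed points are the limits of $h^{\pm n}o$.
\end{proof}

\begin{lemma}\label{lift}
Let $\phi$ be fully irreducible and let $U$ be an open neighborhood of $T_\phi^\mp$ in $\CV$. There is a neighborhood $V$ of $\phi^\pm$ in $\Gb$ such that, for $T\in\AT$ and $g\in\Out$,
$$\pi(T)\in V\Longrightarrow T\in U,\qquad go\in V\Longrightarrow g\cdot S\in U.$$
\end{lemma}

\begin{proof}
By symmetry we may take $U\ni T_\phi^-$. Let $W^\pm$ be disjoint neighborhoods of $\phi^\pm$. By (F4), there is a neighborhood $U'$ of $T_\phi^+$ such that $\pi(U'\cap\AT)\subset W^-$, and such that $go\in W^-$ whenever $g\cdot S\in U'$. By (F1), $\phi^{-n}\cdot(\CV\setminus U)\subset U'$ for some $n$. Then $V=\phi^nW^+$ has the required properties.
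\end{proof}

In particular $T_\phi^\mp$ is the only preimage of $\phi^\pm$ under $\pi$. By (F2), the stabilizer of $\phi^\pm$ contains $\langle\phi\rangle$ with finite index. So two fully irreducible elements either have a common non-zero power, and then the same pair of fixed points, or have disjoint pairs of fixed points.

\begin{coro}[of Theorem \ref{semi}]\label{open}
Let $\phi$ be fully irreducible and atoroidal. There are neighborhoods $V^\pm$ of $\phi^\pm$ such that every fully irreducible $\psi$ with $\psi^\pm\in V^\pm$ is atoroidal and satisfies $\tau_k(T_\psi^+)\leq\tau_k(T_\phi^+)$ for all $k\geq3$.
\end{coro}

\begin{proof}
Theorem \ref{semi} and Lemma \ref{lift} give neighborhoods on which the inequality holds for $3\leq k\leq 2r+1$. By \eqref{GLineq}, $\tau_{2r+1}(T_\phi^+)=0$. Thus all valences in $T_\psi^+$ are at most $2r$, and the inequality holds for every $k$.

A tree with dense orbits and finite valences is free. Indeed, an element that fixes a point has a power that fixes a direction, hence an arc, and this power is trivial by (F1). A conjugacy class that is periodic under $\psi$ has length zero in $T_\psi^+$, because $\lambda_+>1$. It is therefore trivial.
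\end{proof}

\begin{proof}[Proof of Theorem \ref{general} modulo Theorems \ref{semi} and \ref{key}]
For $3\leq k\leq 2r$, choose $\phi_k$ minimizing $\tau_k(T_\phi^+)$ among the atoroidal fully irreducible $\phi\in\Gamma_\mu$. Apply Theorem \ref{key} to each $\phi_k$, with the neighborhoods given by Corollary \ref{open}. Outside an event of exponentially small probability, $R_n$ is fully irreducible and atoroidal, and
$$\tau_k(T_{R_n}^+)\leq\tau_k(T_{\phi_k}^+)\qquad(3\leq k\leq 2r).$$
Since $R_n\in\Gamma_\mu$, all these inequalities are equalities. By \eqref{tau} and descending induction from $k=2r$, the numbers $\tau_3,\ldots,\tau_{2r}$ determine how many entries of the valence list are equal to $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N\subset\Gamma_\mu$ be an infinite subgroup normalized by a finite index subgroup $G$ of $\Out$. We first show that
\begin{equation}\label{theta}
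\begin{array}{c}
N \text{ is non-elementary and contains an atoroidal}\\
\text{fully irreducible element } \theta \text{ with } \m(\theta)=(3).
\end{array}
\end{equation}
By \cite{CL} there is an atoroidal fully irreducible $\phi$ with $\m(\phi)=(3)$. Passing to a power, we assume that $\phi\in G$. Put $E=\{\phi^+,\phi^-\}$. Each translate of $E$ is equal to $E$ or disjoint from it. As $G$ is not virtually cyclic, $gE\cap E=\emptyset$ for some $g\in G$. If $N$ preserved $E$, it would also preserve $gE$. This is impossible, because the stabilizers of $E$ and $gE$ have finite intersection. So $\gamma E\cap E=\emptyset$ for some $\gamma\in N$.

Let $V^\pm$ be given by Corollary \ref{open}. Choose closed neighborhoods $W^\pm\subset V^\pm$ of $\phi^\pm$ to which Lemma \ref{closing} applies, and such that $W^+\cup W^-$ is disjoint from its image under $\gamma$. For large $n$, the element
$$\theta=\phi^n\gamma\phi^{-2n}\gamma\phi^n=(\phi^n\gamma\phi^{-n})(\phi^{-n}\gamma\phi^n)\in N$$
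maps $\Gb\setminus W^-$ into $W^+$. Hence it is fully irreducible and atoroidal, and $\tau_3(T_\theta^+)\leq6$. By \eqref{tau}, $\m(\theta)=(3)$. The fixed points of $\gamma\theta\gamma^{-1}$ differ from those of $\theta$. This proves \eqref{theta}.

Theorem \ref{general} now applies. Its list $\m$ minimizes $\tau_3$, so $\m=(3)$. For $R_n^{-1}$, apply this to the image $\check\mu$ of $\mu$ under inversion, whose semi-group also contains $N$.
\end{proof}

\section{Estimates on the number of stars}

In this section we prove Theorem \ref{semi}, in the stronger form of Proposition \ref{recurrent}. We record a star by a tuple of points of $\partial F$. The repelling tree forces all the relevant tuples to lie near a fixed finite set (Lemmas \ref{finite} and \ref{limit}). In the attracting tree, nearby tuples record exactly the same star (Lemma \ref{rigid}).\\

For a basis $\B$ of $F$ and a point $P$ of a tree $T$, put $\vol(\B,P)=\sum_{x\in\B}d(P,xP)$. We recall four more facts.

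\begin{enumerate}
\item[(F5)] (Bounded backtracking \cite{GJLL,BFH}, see also \cite{CHL}.) If $g$ lies between $g'$ and $g''$ in the Cayley tree of $\B$, then $d(gP,[g'P,g''P])\leq\vol(\B,P)$.
\item[(F6)] \cite{Pau} If $T_n\to T$ and $P\in T$, there are $P_n\in T_n$ with $d(P_n,gP_n)\to d(P,gP)$ for every $g\in F$.
\end{enumerate}

A point $\xi\in\partial F$ is \emph{$T$-bounded} if the points $uP$, for $u$ a prefix of $\xi$, form a bounded set. This does not depend on $P$ or on the basis. In the next two facts $\phi$ is fully irreducible and atoroidal.

\begin{enumerate}
\item[(F7)] \cite{LL} There is an $F$-equivariant map $Q$ from the set of $T_\phi^-$-bounded points to the metric completion of $T_\phi^-$ with the following property. For all $\B$ and $P$, every long enough prefix $u$ of $\xi$ in the basis $\B$ satisfies $d(uP,Q(\xi))\leq2\vol(\B,P)$. By \cite{CH14}, the fibers of $Q$ with at least three points are finite and form finitely many $F$-orbits.
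\item[(F8)] \cite{KL10} There is $c>0$ such that $\|g\|_{T_\phi^+}+\|g\|_{T_\phi^-}\geq c\|g\|_S$ for all $g\in F$.
\end{enumerate}

We note some standard consequences of (F5). Suppose that $\xi$ is $T$-unbounded. Then there is an end $e(\xi)$ of $T$ such that $g_nP\to e(\xi)$ whenever $g_n\to\xi$. For every prefix $u$ of $\xi$ in the basis $\B$, the point $uP$ lies within $\vol(\B,P)$ of the ray $[P,e(\xi))$.

A \emph{line} is a pair $(\xi,\eta)$ of distinct points of $\partial F$. Its \emph{$\B$-vertices} are the elements of $F$ on the geodesic from $\xi$ to $\eta$ in the Cayley tree of $\B$. If $\xi$ and $\eta$ are $T$-unbounded, then $e(\xi)\neq e(\eta)$ and
\begin{equation}\label{near}
d\big(gP,(e(\xi),e(\eta))\big)\leq\vol(\B,P)\quad\text{for every $\B$-vertex $g$ of }(\xi,\eta).
\end{equation}
Finally, if $f$ is cyclically reduced in $\B$ and $u$ is a prefix of $f$, then
\begin{equation}\label{cyc}
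d(P,uP)\leq\|f\|_T+3\vol(\B,P).
\end{equation}
Indeed, $P$ lies within $\vol(\B,P)$ of $[f^{-1}P,fP]$, hence within that distance of the axis or fixed set of $f$. So $d(P,fP)\leq\|f\|_T+2\vol(\B,P)$, and one more use of (F5) gives \eqref{cyc}.\\

Fix $k\geq3$. A tuple $\bx=(\xi_1,\ldots,\xi_k)\in(\partial F)^k$ \emph{marks} the star $(d_1,\ldots,d_k)$ of $T$ if each $\xi_i$ is $T$-unbounded and the end $e(\xi_i)$ lies in the direction $d_i$. The tuple is \emph{centered} if $\xi_1,\xi_2,\xi_3$ begin with three different letters of $\A^{\pm1}$. Its other entries are arbitrary. The set $\K$ of centered tuples is compact. A tuple whose first three entries are distinct has exactly one centered $F$-translate.

\begin{lemma}\label{rigid}
Let $T_0\in\CV$ and let $\bx\in\K$ have $T_0$-unbounded entries. There are open neighborhoods $\NN_{\bx}$ of $\bx$ in $\K$ and $U_{\bx}$ of $T_0$ in $\CV$ such that, for every $T\in U_{\bx}$:
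\begin{enumerate}
\item at most one star of $T$ is marked by a tuple of $\NN_{\bx}$;
\item if two entries of $\bx$ coincide, no star of $T$ is marked by a tuple of $\NN_{\bx}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $P_0\in T_0$ and $v>\vol(\A,P_0)$. Choose prefixes $u_i$ of $\xi_i$ with $d(P_0,u_iP_0)>3v$, taking $u_i=u_j$ when $\xi_i=\xi_j$. Let $\NN_{\bx}$ be the set of tuples whose $i$-th entry begins with $u_i$ for each $i$. By (F6), every $T$ in some neighborhood $U_{\bx}$ of $T_0$ has a point $P$ with
$$\vol(\A,P)<v\qquad\text{and}\qquad d(P,u_iP)>3v\quad(1\leq i\leq k).$$
Fix such $T$ and $P$. Let $p_i$ be the point of $[P,u_iP]$ at distance $2v$ from $P$.

Suppose that $(\eta_1,\ldots,\eta_k)\in\NN_{\bx}$ marks a star $(d_1,\ldots,d_k)$ at a point $b$. Since $u_iP$ is within $v$ of the ray $[P,e(\eta_i))$, this ray passes through $p_i$. For $i<j\leq3$, the identity is an $\A$-vertex of $(\eta_i,\eta_j)$. By \eqref{near}, the first three rays separate from one another within distance $v$ of $P$. So $b$, which is the center of the ends $e(\eta_1),e(\eta_2),e(\eta_3)$, is also the center of $p_1,p_2,p_3$, and $d(P,b)\leq v$.

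It follows that no ray $[p_i,e(\eta_i))$ contains $b$. Thus $d_i$ is the direction at $b$ that contains $p_i$. The star is therefore determined by $p_1,\ldots,p_k$, which proves item 1. If $\xi_i=\xi_j$ with $i\neq j$, then $p_i=p_j$ and $d_i=d_j$. This proves item 2.
\end{proof}

Call a line \emph{$T$-short} if, for every basis $\B$, every $P\in T$ and all $\B$-vertices $g,g'$ of the line,
$$d(gP,g'P)\leq3\vol(\B,P).$$
A tuple is $T$-short if any two distinct points among its entries form a $T$-short line. This is a variant of the dual lamination of Coulbois, Hilion and Lustig \cite{CHL}. Inequalities like \eqref{cyc} and the semicontinuity of dual laminations go back to these authors.

A vertex of a limit line is a vertex of all but finitely many of the approximating lines. Together with (F6), this shows that
\begin{equation}\label{closed}
\{(T,\bx)\in\CV\times\K\,;\ \bx\text{ is $T$-short}\}\quad\text{is closed.}
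\end{equation}

The next lemma is a form of the duality between $T_\phi^+$ and $T_\phi^-$ found by Coulbois and Hilion \cite{CH12}. We prove the version that we need.

\begin{lemma}\label{finite}
Let $\phi$ be fully irreducible and atoroidal, and let $\K_\phi$ be the set of centered $T_\phi^-$-short tuples. Then:
\begin{enumerate}
\item $\K_\phi$ is finite;
\item the entries of its elements are $T_\phi^+$-unbounded;
\item at most $\tau_k(T_\phi^+)$ of its elements have pairwise distinct entries.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T^\pm=T_\phi^\pm$, and let $\Phi\in\Aut$ represent $\phi$. By (F1) there are homotheties $H_\pm$ of $T^\pm$, of ratios $\lambda_+$ and $\lambda_-^{-1}$, such that $H_\pm(gP)=\Phi(g)H_\pm(P)$.
\begin{enumerate}
\item Let $(\xi,\eta)$ be a $T^-$-short line. Both of its ends are $T^-$-bounded, and (F7) gives $d(Q(\xi),Q(\eta))\leq7\vol(\B,P)$ for all $\B$ and $P$. Since
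$$\vol(\Phi^n\A,H_-^nP)=\lambda_-^{-n}\vol(\A,P)\longrightarrow0,$$
we get $Q(\xi)=Q(\eta)$. So the entries of an element of $\K_\phi$ lie in one fiber of $Q$, which has at least three points. By (F7), $\K_\phi$ meets finitely many $F$-orbits of tuples, and it meets each of them once.

\item Every prefix of a point $\xi\in\partial F$ becomes cyclically reduced after appending at most one letter. By (F8), $\xi$ cannot be both $T^+$-bounded and $T^-$-bounded.

\item Let $\mathcal D$ be the set of all $T^-$-short tuples with pairwise distinct entries. It is $F$-invariant and consists of finitely many orbits. It is enough to construct an equivariant injection from $\mathcal D$ into the set of $k$-stars of $T^+$.

The automorphism $\Phi$ preserves $\mathcal D$, since it permutes the bases and $H_-$ multiplies all distances by the same factor. Replacing $\Phi$ by a power, we assume that it preserves each $F$-orbit in $\mathcal D$. Let $\bx\in\mathcal D$ and choose $g\in F$ with $g\Phi(\bx)=\bx$. The homothety $gH_+$ fixes the $k$ distinct ends $e(\xi_i)$. It also has a unique fixed point $b$ in the completion of $T^+$. The rays from $b$ to two distinct fixed ends meet in an invariant compact segment, which is reduced to $b$ because $\lambda_+>1$. Hence $b\in T^+$, and $\bx$ marks a star at $b$. The map sending $\bx$ to this star is equivariant.

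Suppose that $\bx'\in\mathcal D$ marks the same star, and let $g'\Phi(\bx')=\bx'$. Then $gH_+b=b=g'H_+b$, so $g=g'$ because the action is free. The ends $e(\xi_i)$ and $e(\xi_i')$ are thus fixed by $gH_+$ and lie in the same direction at $b$. By the previous paragraph they are equal, and so $\xi_i=\xi_i'$.\qedhere
\end{enumerate}
\end{proof}

We now produce short lines. Let $T$ be a tree and $(\alpha_j)$ a sequence in $\Out$. Put
$$s_j=|S\alpha_j|,\qquad t_j=|T\alpha_j|,\qquad S_j=s_j^{-1}S\alpha_j,\qquad T_j=t_j^{-1}T\alpha_j .$$
We say that $(\alpha_j)$ \emph{contracts} $T$ if $s_j\to\infty$ and $t_j/s_j\to0$. For a non-trivial $g\in F$, let $g^\infty=\lim g^n\in\partial F$.

\begin{lemma}\label{limit}
Suppose that $(\alpha_j)$ contracts $T$ and that $S_j\to T'$ in $\CV$. Let $\ell=(g_1^\infty,g_2^\infty)$ be a line, where $g_1$ and $g_2$ are hyperbolic in $T$. Let $a_j\in\Aut$ be any representatives of $\alpha_j$. If $a_j^{-1}(\ell)$ converges to a line $\ell'$, then $\ell'$ is $T'$-short.
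\end{lemma}

\begin{proof}
Fix $O\in T$. The $\A$-vertices of $\ell$ stay at bounded distance from the positive powers of $g_1$ and $g_2$. These powers move $O$ at linear speed towards two distinct ends of $T$. Hence there are $c_0,C_0>0$ such that every word $w$ read along $\ell$ in the basis $\A$ satisfies
\begin{equation}\label{qg}
d(O,wO)\geq c_0|w|-C_0 .
\end{equation}

Suppose that $\ell'$ is not $T'$-short. Then there are a basis $\B$, a point $P\in T'$ and $\B$-vertices $h$ and $hu$ of $\ell'$ such that $D:=d(P,uP)$ and $v:=\vol(\B,P)$ satisfy $D>3v$. By (F6), choose $P_j\in S_j$ such that
$$D_j:=d(P_j,uP_j)\to D,\qquad v_j:=\vol(\B,P_j)\to v .$$
Let $f$ be a cyclically reduced word in $\B$ with prefix $u$. For large $j$, the elements $1$ and $u$ are $\B$-vertices both of $h^{-1}a_j^{-1}(\ell)$ and of $((f^{-1})^\infty,f^\infty)$. By \eqref{near}, the geodesics of $S_j$ defined by these two lines share a segment of length $D_j-2v_j$. By \eqref{cyc}, $\|f\|_{S_j}\geq D_j-3v_j$.

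We read these two statements in $S$. Put $L_j=s_j(D_j-3v_j)$. The axis of $a_j(f)$ shares a segment of length $L_j$ with a translate of $\ell$, and $\|a_j(f)\|_S\geq L_j$. So some cyclically reduced conjugate of $a_j(f)$, in the basis $\A$, has a prefix of length at least $L_j-2$ that is read along $\ell$. Now \eqref{cyc} and \eqref{qg} give
$$t_j\|f\|_{T_j}=\|a_j(f)\|_T\geq c_0(L_j-2)-C_0-3\vol(\A,O).$$
The numbers $\|f\|_{T_j}$ are bounded, since $\CV$ is compact. Dividing by $s_j$ and letting $j\to\infty$, we obtain $0\geq c_0(D-3v)$, a contradiction.
\end{proof}

\begin{prop}\label{recurrent}
Let $\phi$ be fully irreducible and atoroidal, and let $k\geq3$. There are open neighborhoods $U^\pm$ of $T_\phi^\pm$ in $\CV$ with the following property. Let $T$ be a tree and let $(\alpha_j)$ be a sequence that contracts $T$. If $S_j$ converges to a point of $U^-$, and $T_j\in U^+$ for all large $j$, then
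$$\tau_k(T)\leq\tau_k(T_\phi^+).$$
\end{prop}

\begin{proof}
By Lemma \ref{finite}, we can apply Lemma \ref{rigid} to $T_0=T_\phi^+$ and to each of the finitely many $\bx\in\K_\phi$. Let $U^+$ be the intersection of the sets $U_{\bx}$, and let $\NN$ be the union of the sets $\NN_{\bx}$. Let $U^-$ be the set of $T'\in\CV$ all of whose centered short tuples lie in $\NN$. This set contains $T_\phi^-$. It is open by \eqref{closed} and the compactness of $\K\setminus\NN$.

Let $T$ and $(\alpha_j)$ be as in the statement, with $S_j\to T'\in U^-$. Let $\Sigma$ be a finite set of $k$-stars of $T$ lying in distinct $F$-orbits. We must show that $\#\Sigma\leq\tau_k(T_\phi^+)$.

By minimality, $T$ is the union of the axes of its hyperbolic elements. So every direction contains the attracting end of a hyperbolic element. Each $\sigma\in\Sigma$ is therefore marked by a tuple $\bx^\sigma=(g_1^\infty,\ldots,g_k^\infty)$ in which all the $g_i$ are hyperbolic in $T$.

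Choose representatives $a_j$ of $\alpha_j$, and regard $T_j$ as the rescaled space $T$ with the action precomposed by $a_j$. In $T_j$ the stars of $\Sigma$ still lie in distinct orbits, and $a_j^{-1}(\bx^\sigma)$ marks $\sigma$. Let $\bx_j^\sigma$ be the centered translate of $a_j^{-1}(\bx^\sigma)$. For each $j$, the tuples $\bx_j^\sigma$, $\sigma\in\Sigma$, mark pairwise distinct stars of $T_j$.

Pass to a subsequence along which each $\bx_j^\sigma$ converges in $\K$. Translating by an element of $F$ amounts to changing the representative $a_j$. So Lemma \ref{limit} shows that the limits are $T'$-short, and hence lie in the open set $\NN$.

Now fix a large $j$. Then $T_j\in U^+$, and for each $\sigma$ there is $\bx(\sigma)\in\K_\phi$ with $\bx_j^\sigma\in\NN_{\bx(\sigma)}$. By Lemma \ref{rigid}, the map $\sigma\mapsto\bx(\sigma)$ is injective and its values have pairwise distinct entries. Item 3 of Lemma \ref{finite} gives $\#\Sigma\leq\tau_k(T_\phi^+)$.
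\end{proof}

\begin{remark}\label{sj}
If $S_j$ converges to the repelling tree of a fully irreducible element, then $s_j\to\infty$. Indeed, by (F1) the limit tree has non-trivial elements of arbitrarily small translation length, whereas every non-trivial element has length at least $1/s_j$ in $S_j$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{semi}]
Take $U^\pm$ from Proposition \ref{recurrent}, and put $T=T_\psi^+$ and $\alpha_j=\psi^{-j}$. By (F1) we have $S_j\to T_\psi^-\in U^-$, $T_j=T_\psi^+\in U^+$ and $t_j\to0$. By Remark \ref{sj}, the sequence $(\alpha_j)$ contracts $T$, so the proposition applies.
\end{proof}

\section{End of the proof of Theorem \ref{key}}

We now use the independence argument of \cite[Section 4]{Aoun}, whose earlier sources are listed there. Applied once, it gives a small probability of failure. To make this probability exponentially small, we discard the two letters responsible for a failure and try again. This is a simple form of the pivoting of Gou\"ezel \cite{Gou}, and extracting a Schottky set from a convolution power follows \cite{BMSS,Gou}. For bounded support, results on random axes that follow a prescribed axis can be found in \cite{MS,KMPT1}.

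\begin{proof}[Proof of Theorem \ref{key}]
We may assume that $V^\pm$ are open. Put $M=2\cdot36^2$.\\

\noindent\emph{Step 1: a family of contracting elements.} As $\Gamma_\mu$ is non-elementary, it contains a fully irreducible element whose fixed points differ from $\phi^\pm$. A high power $\gamma$ of this element moves the set $\{\phi^+,\phi^-\}$ off itself. By Lemma \ref{closing}, $\phi^n\gamma\phi^n$ is fully irreducible for large $n$, and its attracting and repelling points tend to $\phi^+$ and $\phi^-$. It fixes neither $\phi^+$ nor $\phi^-$. So $\Gamma_\mu$ contains fully irreducible elements $h_1,\ldots,h_M$ whose $2M$ fixed points are distinct, with $h_a^\pm\in V^\pm$.

Choose disjoint open neighborhoods $W_a^\pm$ of $h_a^\pm$ and a constant $K$ such that $(x|y)_o\leq K$ whenever $x,y\in\G$ lie in two different sets. Then shrink these sets so that:
\begin{itemize}
\item $(x|y)_o>K$ whenever $x,y\in\G$ lie in the same set;
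\item $\overline{W_a^\pm}\subset V^\pm$, and Lemma \ref{closing} applies to each pair $(W_a^+,W_a^-)$.
\end{itemize}
Replacing the $h_a$ by suitable powers, we assume that they all lie in the support of one convolution power $\mu^{*q}$, and that $h_a(\Gb\setminus W_a^-)\subset W_a^+$. The last inclusion then also holds for $h_a^2$.\\

\noindent\emph{Step 2: uniform non-concentration.} For $g\in\Out$, say that a pair $(a,b)$ is \emph{$g$-bad} if $W_a^-\cap gW_b^+\neq\emptyset$. We claim that, for every $g$,
\begin{equation}\label{bad}
\#\{(a,b)\,;\ (a,b)\text{ is $g$-bad}\}\leq M^2/36 .
\end{equation}
Suppose that $a\neq a'$, $b\neq b'$, and that $(a,b)$, $(a,b')$, $(a',b)$, $(a',b')$ are all $g$-bad. The four intersections are open, so they contain points $x,y,z,w$ of $\G$, in this order. The quantity
$$(x|y)_p+(z|w)_p-(x|z)_p-(y|w)_p$$
does not depend on the base point $p$. By the choice of $K$, it is positive for $p=o$ and negative for $p=go$. This is a contradiction.

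Let $n_a$ be the number of $b$ such that $(a,b)$ is $g$-bad. We have just shown that $\sum_an_a(n_a-1)\leq M^2$. Hence $(\sum_an_a)^2\leq M\sum_an_a^2\leq2M^3$, which is \eqref{bad}.\\

\noindent\emph{Step 3: independence.} Fix arbitrary $w_0,\ldots,w_l\in\Out$. Let $a_1,\ldots,a_l$ be independent and uniform in $\{1,\ldots,M\}$, and put
\begin{equation}\label{word}
R=w_0\,h_{a_1}^2\,w_1\,h_{a_2}^2\cdots h_{a_l}^2\,w_l .
\end{equation}
We claim that $R$ has a conjugate $\psi$ as in the theorem with probability at least $1-6\cdot2^{-l}$.

Read the word \eqref{word} cyclically. For distinct positions $i,j\in\{1,\ldots,l\}$, let $g_{ij}$ be the product of all the factors strictly after $h_{a_i}^2$ and strictly before $h_{a_j}^2$ in the cyclic order. Call $(i,j)$ a \emph{failure} if $(a_i,a_j)$ is $g_{ij}$-bad. Start with all the positions. As long as there is a failure $(i,j)$ in which $i$ and $j$ both remain and $j$ is the next remaining position after $i$, delete $i$ and $j$. The word \eqref{word} and the elements $g_{ij}$ are not changed by a deletion.

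Suppose that the process stops with remaining positions $i_1<\cdots<i_p$, where $p\geq2$. Consider the conjugate
$$\psi=h_{a_{i_1}}\,g_{i_1i_2}\,h_{a_{i_2}}^2\,g_{i_2i_3}\cdots h_{a_{i_p}}^2\,g_{i_pi_1}\,h_{a_{i_1}}$$
of $R$. For cyclically consecutive remaining positions $i,j$, the element $g_{ij}$ maps $W_{a_j}^+$ into the complement of $W_{a_i}^-$. Applying the factors from right to left, we see that $\psi$ maps $\Gb\setminus W_{a_{i_1}}^-$ into $W_{a_{i_1}}^+$. By Lemma \ref{closing}, $\psi$ is as required.

Otherwise $\lfloor l/2\rfloor$ pairs have been deleted. Write an opening bracket at the first position of each deleted pair and a closing bracket at the second. The positions between those of a deleted pair are filled by earlier pairs, nested inside it. So the brackets determine the pairs, and at most $3^l$ systems of pairs can occur.

Fix one such system, together with an order in which its pairs can be deleted. For each of its pairs $(i,j)$, the element $g_{ij}$ depends only on the labels at the positions of earlier pairs. The labels $a_i$ and $a_j$ are independent of those labels and of each other. By \eqref{bad}, conditionally on the earlier labels, $(i,j)$ is a failure with probability at most $1/36$. So the process leaves fewer than two positions with probability at most
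$$3^l\,36^{-\lfloor l/2\rfloor}\leq6\cdot2^{-l}.$$

\noindent\emph{Step 4: conclusion.} Write $\mu^{*2q}=\epsilon\mu_0+(1-\epsilon)\mu_1$, where $0<\epsilon<1$, the measure $\mu_0$ is uniform on $\{h_1^2,\ldots,h_M^2\}$, and $\mu_1$ is a probability measure. Cut $X_1\cdots X_n$ into $\lfloor n/2q\rfloor$ blocks of length $2q$ and a remainder. Sample the blocks independently, from $\mu_0$ with probability $\epsilon$ and from $\mu_1$ otherwise. Condition on these choices, on the blocks sampled from $\mu_1$, and on the remainder. Then $R_n$ has the form \eqref{word}. The number $l$ is binomial with parameters $\lfloor n/2q\rfloor$ and $\epsilon$. By Step 3, the conclusion of the theorem fails with probability at most
\[6\,\E(2^{-l})=6\,(1-\epsilon/2)^{\lfloor n/2q\rfloor}.\qedhere\]
\end{proof}

Theorems \ref{main} and \ref{general} are now proved. For the limit tree, the two independent pieces are the past and the future of the walk.

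\begin{proof}[Proof of Theorem \ref{trees}]
Let $\theta$ be given by \eqref{theta}, so that $\theta^{\pm1}\in\Gamma_\mu$. Extend the increments to an independent sequence $(X_i)_{i\in\Z}$ with law $\mu$, and put $\check R_n=X_0^{-1}X_{-1}^{-1}\cdots X_{1-n}^{-1}$. By \cite[Theorem 1.1]{MT}, which needs no moment assumption, $R_no$ and $\check R_no$ converge almost surely to points $Z$ and $\check Z$ of $\partial\G$. Their laws are non-atomic, and stationary for $\mu$ and $\check\mu$ respectively. The support of each law is closed, infinite and invariant under $\theta^{\pm1}$. It therefore contains $\theta^+$ and $\theta^-$.

Let $V^\pm$ be open neighborhoods of $\theta^\pm$. For $n_0$ large enough, the two events
$$\{Z\in V^-\}\qquad\text{and}\qquad\{\check R_no\in V^+\text{ for all }n\geq n_0\}$$
have positive probability. They are independent, so their intersection has positive probability. By ergodicity, the shifted sequence $(X_{i+n})_{i\in\Z}$ almost surely lies in this intersection for infinitely many $n\geq n_0$. For such $n$ we have $R_n^{-1}Z\in V^-$ and $R_n^{-1}o\in V^+$. Letting $V^\pm$ run through countable bases of neighborhoods, we almost surely obtain times $n_j$ such that $\alpha_j=R_{n_j}$ satisfies
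$$\alpha_j^{-1}Z\to\theta^-,\qquad\alpha_j^{-1}o\to\theta^+ .$$

Let $T\in\AT$ be any tree with $\pi(T)=Z$. By Lemma \ref{lift}, $T_j\to T_\theta^+$ and $S_j\to T_\theta^-$. We check that $(\alpha_j)$ contracts $T$. By Remark \ref{sj}, $s_j\to\infty$. There is $L$ such that $\|g\|_T\leq L\|g\|_S$ for all $g\in F$, and so $t_j\|g\|_{T_j}\leq Ls_j\|g\|_{S_j}$. Hence, for every $g\neq1$,
$$\limsup_{j\to\infty}\frac{t_j}{s_j}\leq L\,\frac{\|g\|_{T_\theta^-}}{\|g\|_{T_\theta^+}} .$$
Applying high powers of $\theta$ to the conjugacy class of $g$ makes the right-hand side arbitrarily small. So $t_j/s_j\to0$.

Proposition \ref{recurrent}, applied to $\theta$ with $k=3$ and $k=4$, gives $\tau_3(T)\leq6$ and $\tau_4(T)=0$. As in the proof of Corollary \ref{open}, the action on $T$ is free. In particular $T$ is not a line, so it has a branch point. All its branch points have valence three, and each orbit of them contributes $6$ to $\tau_3(T)$. So there is exactly one orbit.
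\end{proof}

The following example explains Remark \ref{rem-positive}.

\begin{example}\label{positive}
\upshape
Write $\A=\{x_1,\ldots,x_r\}$. Let the support of $\mu$ consist of the permutations of $\A$ and the Nielsen automorphisms $x_i\mapsto x_ix_j$ and $x_i\mapsto x_jx_i$, $i\neq j$. This set generates $\Out$ as a group. We check that no atoroidal fully irreducible $\psi\in\Gamma_\mu$ has $\m(\psi)=(3)$.

Such a $\psi$ is represented by a positive automorphism. This automorphism induces a train track map $f$ of $S$ that sends positive edges to positive paths. Give the edges their Perron--Frobenius lengths. Then $T_\psi^+$ is the metric quotient of $S$ for the pseudo-distance $\lim\lambda_+^{-n}d(f^nx,f^ny)$ \cite{GJLL}, and positive paths embed in it isometrically. Suppose that two subarcs of edges have the same non-degenerate image in $T_\psi^+$. Their images under $f^n$ have length of order $\lambda_+^n$, and their corresponding endpoints are at distance $o(\lambda_+^n)$. For large $n$ they therefore cross a common edge in the same sense. So the two subarcs induce the same orientation on their image.

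Every segment of $T_\psi^+$ is covered by the images of finitely many edges. Hence each direction is either incoming or outgoing, in an $F$-invariant way. The geodesic joining the attracting ends of $x_1$ and $x_2$ is oriented outwards near both of its ends, so it contains a point with two outgoing directions. In the same way, the repelling ends of $x_1$ and $x_2$ give a point with two incoming directions. Both points are branch points, since every point lies on the image of a bi-infinite positive path. They cannot belong to a single orbit of valence three.
\end{example}

\end{document}
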